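\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\<{\langle}
\def\>{\rangle}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\B{{\mathcal B}}
\def\K{{\mathcal K}}
\def\F{{\mathcal F}}
\def\HH{{\mathcal H}}
\def\Lip{\operatorname{Lip}}
\def\Leb{\operatorname{Leb}}
\def\osc{\operatorname{osc}}

\begin{document}

\title{Exponential mixing for the Navier--Stokes equations on the sphere under random kicks with finitely many values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Navier--Stokes equations on the two-dimensional sphere, with arbitrary viscosity, perturbed at integer times by i.i.d.\ kicks. We prove that the stationary measure is unique and exponentially mixing for a weakly open and dense set of kick laws on a Hilbert cube. This set contains laws with finite support, for which the solution has an atomic law at every time. We also obtain a density for the stationary law of any number of modes fixed in advance. The proof inserts small smooth perturbations into the noise and balances their cost against the regularity they produce.
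\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the long time behaviour of Markov chains
\begin{equation}
u_n=S(u_{n-1})+\eta_n,\qquad n\geq1, \label{chain}
\end{equation}
on a Hilbert space $H$. The map $S$ is the time one flow of a dissipative PDE and the kicks $\eta_n$ are independent with law $\mu$. If sufficiently many modes of $\eta_n$ have a regular density, it is classical that the chain has a unique stationary measure, which attracts all initial laws exponentially fast. We ask whether this remains true when $\mu$ has no density in any direction, and in particular when the force is produced by throwing a die. We do not assume that $S$ is a contraction, and we assume nothing about the signs of the leading Lyapunov exponents.

An informal description of our answer is as follows. Let $\ell$ be a law with a density, bounded above and below, on a Hilbert cube. We show that every law $\mu$ on the cube which is \emph{weakly} close to $\ell$ gives an exponentially mixing chain. Such a statement cannot follow from continuity alone. For instance, the chain $x\mapsto2x+\eta$ on $\R/\mathbb Z$, with $\eta$ uniform on $N^{-1}\mathbb Z/\mathbb Z$, has at least two stationary measures for every $N$. Besides dissipation and smoothing, we use two hypotheses. The first is a dichotomy between low and high modes for the linearized equation, at arbitrarily high frequencies (Assumption \ref{A2}). The second says that $S$ is genuinely nonlinear: the singular values of the Hessian of $\<\zeta,S(\cdot)\>$ decay only polynomially (Assumption \ref{A3}).

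These hypotheses are designed for the Navier--Stokes equations on the unit sphere $\mathbb S^2$. In terms of the vorticity they read
\begin{equation}
\partial_tw-\nu\Delta w+\{\Delta^{-1}w,w\}=\sum_{n\geq1}\eta_n\,\delta(t-n), \label{NS}
\end{equation}
with $\nu>0$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. We work with flows of zero angular momentum. So $H$ is the subspace of $L^2(\mathbb S^2)$ spanned by the real spherical harmonics $e_1,e_2,\dots$ of degree at least $2$, listed by increasing degree. A particular case of Theorem \ref{ThNS} concerns the kicks
\begin{equation}
\eta_n=M\sum_{j=1}^Nj^{-s}\,\frac{\xi_{n,j}}N\,e_j,\qquad \xi_{n,j}\ \text{i.i.d.\ uniform on }\{-N,\dots,N\}, \label{dice}
\end{equation}
where $s$ is a large absolute constant. \emph{For every $\nu>0$, every $M>0$ and all sufficiently large $N$, equation (\ref{NS}) with the kicks (\ref{dice}) has a unique stationary measure and is exponentially mixing.}

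When the viscosity is large, trajectories driven by the same noise approach each other and no density is needed (Mattingly \cite{M}). For arbitrary viscosity there are three main methods. The first goes back to Kuksin and Shirikyan \cite{KS00}, E, Mattingly and Sinai \cite{EMS} and Bricmont, Kupiainen and Lefevere \cite{BKL}. It couples the determining modes, all of which are forced (see also \cite{KS,KZ}). The second, due to Hairer and Mattingly \cite{HM}, treats a few forced modes by Malliavin calculus, and has been extended to certain jump noises in \cite{PZZ}. The third relies on controllability and applies to bounded noises which are localized in space or in frequency (Shirikyan \cite{Sh}; Kuksin, Nersesyan and Shirikyan \cite{KNS}), or correlated in time \cite{KS25,GK}. In each method a small difference between two solutions is compensated by a small shift of the noise, which has to change the law of the noise only slightly. A finitely supported law admits no such shift. To our knowledge, uniqueness at arbitrary viscosity was open for kicks with finitely many values, apart from regimes in which trajectories synchronize.

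For finitely many diffeomorphisms of a compact manifold much more is known. DeWitt and Dolgopyat \cite{DD} prove an essential spectral gap, and the stability of exponential mixing, for conservative systems which are coexpanding on average. B\'enard and Zhang \cite{BZ} study equidistribution near the conservative regime. Absolute continuity of stationary measures is obtained in \cite{BLOR,BEFR}. These results use the volume of the manifold and the invertibility of the maps. In (\ref{chain}) there is no volume and $DS$ is compact.

Our argument exploits the strong dissipation instead. Let $g$ oscillate at a very small scale. For a fixed sequence of future kicks, $g(u_n)$ depends locally on a bounded number of linear forms in $u_0$. The nonlinearity makes these forms very sensitive to the kicks. The oscillations therefore cancel in $\E g(u_n)$, except for $u_0$ in a set of arbitrarily large codimension. On the other hand, the past kicks spread the solution in all but a bounded number of directions, so it avoids the exceptional set. It follows that a small smooth noise may be added at little cost, and this noise regularizes.

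Several ingredients are borrowed. The cancellation is an $L^2$ transversality argument of the kind used by Falconer \cite{F}, Tsujii \cite{T} and in \cite{DD}. Lemma \ref{exchange} is a finite time version of the absolute continuity of stable holonomies. Weighing an approximation error against the blow-up of a smooth approximation is the method of Fournier and Printems \cite{FP}, Debussche and Romito \cite{DR} and Bally and Caramellino \cite{BC17}; it is combined with a Lindeberg decomposition of semigroups in \cite{BC19}. The dichotomy is a cone condition from the theory of inertial manifolds. We obtain it by conjugating away part of the transport term, as Kostianko and Zelik \cite{KoZ} do on the circle, using Weinstein's averaging \cite{W}. Inertial manifolds on the sphere are the subject of the recent preprint \cite{IM}, and we claim no novelty for this ingredient. We include a proof because we need it for trajectories with jumps.

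Our result has two limitations. The number of values of the kicks is large and we do not estimate it. Moreover the dichotomy uses the spectral gaps of the sphere, so the torus is not covered.

Section \ref{sect:results} contains the hypotheses and the statements. In Section \ref{sect:reg} we prove the estimates on the past and on the future of the chain. They are combined in Section \ref{sect:proofs}. The hypotheses are checked for (\ref{NS}) in Appendices \ref{app:A} and \ref{app:B}.

\section{Notation and main results}\label{sect:results}

\subsection{Notation}

Let $H$ be a real Hilbert space with norm $|\cdot|$ and orthonormal basis $(e_j)_{j\geq1}$. The space $H^r$ has norm $\|u\|_r^2=\sum_jj^r\<u,e_j\>^2$. We fix increasing integers $d_l$ with $d_{l+1}\leq2d_l$ for large $l$, and we call $l$ a \emph{level}. We let $H_l$ be the span of $e_1,\dots,e_{d_l}$, $\Pi_l$ the orthogonal projection on $H_l$, and $Q_l=I-\Pi_l$. A \emph{slice} of level $l$ is a translate of $H_l$, with its Lebesgue measure $\Leb$. For (\ref{NS}), $H_l$ consists of the harmonics of degrees $2,\dots,l$. Thus $d_l=(l+1)^2-4$, and $\|\cdot\|_r$ is equivalent to the Sobolev norm of order $r$.

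The orthogonal projection on a subspace $W$ is $\Pi_W$. The singular values of a compact operator are $\sigma_1\geq\sigma_2\geq\dots$. For a set $B$ we put $B^{[\delta]}=\{u:\operatorname{dist}(u,B)\leq\delta\}$. We write $W_\infty(\mu,\mu')\leq\theta$ if $\mu$ and $\mu'$ have a coupling $(\eta,\eta')$ with $|\eta-\eta'|\leq\theta$ almost surely.

The transition operator of (\ref{chain}) is $P_\mu f(u)=\int f(S(u)+\eta)\mu(d\eta)$. A \emph{word} of length $n$ is a sequence of kicks $\omega=(\eta_1,\dots,\eta_n)$, and $S_\omega$ is the corresponding map $u_0\mapsto u_n$. Given a level $l$ and points $u_0,\dots,u_{n-1}$, which need not form a trajectory, we set for $0\leq i\leq j\leq n$
\begin{equation}
J_{i,j}=DS(u_{j-1})\cdots DS(u_i),\qquad E_j=J_{0,j}H_l,\qquad F_j=\ker(\Pi_lJ_{j,n}), \label{EF}
\end{equation}
with $J_{i,i}=I$. Any space obtained as $E_j$ is called \emph{horizontal} of level $l$.

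\subsection{Main results}

We begin with the usual dissipation and smoothing properties.

\begin{assumption}\label{A1}
There is $q\in(0,1)$ such that $|S(u)|\leq q|u|$ for all $u$. For every $r\geq0$ the map $S:H\to H^r$ is $C^3$, and it is bounded on bounded sets together with its first three derivatives.
\end{assumption}

The next two hypotheses involve a fixed number $s>0$. One of them concerns the linearized dynamics.

\begin{assumption}\label{A2}
For every bounded set $\B\subset H^s$ there are $C_0\geq1$ and, for all large $l$, numbers $0<b_l<a_l\leq1$ with
\[
a_l\geq e^{-C_0d_l},\qquad b_l\leq e^{-d_l/C_0},\qquad b_l/a_l\to0,
\]
such that for all $n$ and all $u_0,\dots,u_{n-1}\in\B$,
\begin{align*}
|v|&\leq C_0|\Pi_lv| &&\text{for }v\in E_j,\ j\leq n,\\
|DS(u_j)v|&\geq a_l|v| &&\text{for }v\in E_j,\ j<n,\\
|DS(u_j)v|&\leq b_l|v| &&\text{for }v\in F_j,\ j<n.
\end{align*}
\end{assumption}

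The other concerns the self-adjoint operator $\HH_{u,\zeta}$ defined by $\<\HH_{u,\zeta}v,v'\>=\<\zeta,D^2S(u)(v,v')\>$.

\begin{assumption}\label{A3}
There is $a>0$ with the following property. For every bounded $\B\subset H^s$ and every $c>0$ there is $C$ such that, if $u\in\B$, $|\zeta|\leq1$ and $|DS(u)^*\zeta|\geq c$, then
\[
\|\HH_{u,\zeta}Q_l\|\leq Cd_l^{-a}\quad\text{for all }l,\qquad \sigma_i(\HH_{u,\zeta})\geq C^{-1}i^{-a}\quad\text{for all }i.
\]
\end{assumption}

We finally describe the noise. Let $\beta_j>0$ be such that $\sum_jj^s\beta_j^2<\infty$ and $1/\beta_j$ grows at most polynomially. Consider the compact cube
\[
\K=\{\eta\in H:|\<\eta,e_j\>|\leq\beta_j\text{ for all }j\},
\]
and let $\ell_0$ be the product of the uniform laws on its sides. A \emph{reference law} is a probability $\ell$ on $\K$ such that $C^{-1}\ell_0\leq\ell\leq C\ell_0$ for some $C$.

\begin{theorem}\label{Main}
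Suppose that Assumptions \ref{A1}, \ref{A2} and \ref{A3} hold. Let $\ell$ be a reference law and $d\in\mathbb N$. There are $\theta,\kappa,C>0$ such that the following holds for every probability $\mu$ on $\K$ with $W_\infty(\mu,\ell)\leq\theta$.

\smallskip
\textbf{A.} The chain (\ref{chain}) has a unique stationary measure $\pi_\mu$ on $H$. For every Lipschitz $f:H\to\R$, every $u\in H$ and every $n\geq0$,
\begin{equation}
\Big|P_\mu^nf(u)-\int f\,d\pi_\mu\Big|\leq C(1+|u|)e^{-\kappa n}\Lip(f). \label{mix}
\end{equation}

\textbf{B.} Under $\pi_\mu$, the vector $(\<u,e_1\>,\dots,\<u,e_d\>)$ has a density in $\R^d$.
\end{theorem}

\begin{theorem}\label{ThNS}
There is an absolute constant $s$ such that, for every $\nu>0$, the time one map of the unforced equation (\ref{NS}) satisfies Assumptions \ref{A1}, \ref{A2} and \ref{A3}.

For every $\nu>0$, every cube $\K$ as above and every $d$, there is a weakly open and dense set $\mathcal O$ of probabilities on $\K$ on which \textbf{A} and \textbf{B} hold for (\ref{NS}), with locally uniform constants. The set $\mathcal O$ contains all reference laws. In particular it contains a dense set of finitely supported laws and, if $\beta_j=Mj^{-s}$, the law of (\ref{dice}) for all large $N$.
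\end{theorem}

\section{Regularity results}\label{sect:reg}

In this section we work under the hypotheses of Theorem \ref{Main}. Section \ref{sect:past} deals with the past of the chain, and Sections \ref{sect:cov} and \ref{sect:lemma} with its future.

\subsection{Choice of the constants}\label{sect:const}

Put
\[
r_0=1+\sup_{\K}\|\cdot\|_s,\qquad r_1=\frac{r_0+1}{1-q},\qquad r_2=r_0+1+\sup_{|u|\leq r_1}\|S(u)\|_s.
\]
For $0\leq t\leq1$ let $\B_t=\{|u|\leq r_1-t,\ \|u\|_s\leq r_2-t\}$, and write $\B=\B_0$. These sets are convex and compact in $H$. From now on all kicks belong to $\K'=\{\|\eta\|_s\leq r_0\}$. Then $S(u)+\eta\in\B_1$ whenever $|u|\leq r_1$. Assumptions \ref{A2} and \ref{A3}, and the definition of horizontal spaces, are always used with this set $\B$. Lipschitz functions on $\B$ are extended to $H$, when necessary, without changing the supremum norm or the Lipschitz constant.

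A law $\mu$ on $\K'$ is \emph{$\theta$-admissible} if $W_\infty(\mu,\ell)\leq\theta$. A \emph{$\theta$-chain} is a chain (\ref{chain}) with deterministic $u_0\in\B$ and independent kicks whose laws are $\theta$-admissible. These laws may depend on time.

Let $\beta'_j=\sup_{|u|\leq r_1}|\<S(u),e_j\>|$. By Assumption \ref{A1}, $\sum_j\beta'_j/\beta_j<\infty$. Let $\gamma_0$ be the product of the uniform laws on $[-\beta_j-\beta'_j,\beta_j+\beta'_j]$, and let $\gamma$ be its restriction to $\B_1$. With $C_*=\|d\ell/d\ell_0\|_\infty\prod_j(1+\beta'_j/\beta_j)$ we have
\begin{equation}
\ell\{\eta:S(u)+\eta\in B\}\leq C_*\gamma(B)\qquad\text{for all $u\in\B$ and all Borel sets $B$.} \label{dom}
\end{equation}

Fix a level $l_0$, with $d_{l_0}\geq d$, from which Assumption \ref{A2} applies. Let $\Lambda\geq\max(2,1/a_{l_0})$ bound the first three derivatives of $S:H\to H$ on $\{|u|\leq r_1\}$. For words of length $n$ we then have on $\B$
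\[
\|DS_\omega\|\leq\Lambda^n,\qquad\|D^2S_\omega\|\leq\Lambda^{2n}.
\]
Next fix a level $m\geq l_0$ such that
\begin{equation}
\sup_{u\in\B}\|Q_mDS(u)\|\leq\Lambda^{-3},\qquad b_l\leq\Lambda^{-10}\ \text{ and }\ 2\Lambda b_l\leq a_l\quad\text{for all }l\geq m. \label{m}
\end{equation}
Constants $c,C$ depend only on the objects fixed so far. Constants $C_l,C_k$ may also depend on the indicated level.

We record three consequences of Assumption \ref{A2}. Since $\Pi_lJ_{j,n}$ maps $E_j$ bijectively onto $H_l$, we have $H=E_j\oplus F_j$. The projection on $E_j$ along $F_j$ is $\Gamma_j=(\Pi_lJ_{j,n}|_{E_j})^{-1}\Pi_lJ_{j,n}$, and $\Gamma_{j+1}DS(u_j)=DS(u_j)\Gamma_j$. We have $\|\Gamma_n\|\leq C_0$, and for $j<n$ we have $\Lambda|v|\geq a_l|\Gamma_jv|-b_l(|v|+|\Gamma_jv|)$. Hence
\begin{equation}
\|\Gamma_j\|\leq C_l,\qquad\|J_{0,n}-J_{0,n}\Gamma_0\|\leq C_lb_l^n. \label{rank}
\end{equation}
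Now take $l=m$, $\zeta_n\in H_m$ and $\zeta_j=J_{j,n}^*\zeta_n$. For a unit vector $v$, write $\Gamma_{j+1}v=DS(u_j)v'$ with $v'\in E_j$ and $|v'|\leq C_m/a_m$. Since $\zeta_{j+1}\perp F_{j+1}$, we get $\<\zeta_{j+1},v\>=\<\zeta_j,v'\>$. So there is a constant $c_0\in(0,1)$ such that
\begin{equation}
c_0|\zeta_{j+1}|\leq|\zeta_j|\leq\Lambda|\zeta_{j+1}|. \label{dual}
\end{equation}
Finally put $c_1=\log\Lambda/(4C_0+4\log\Lambda)$. For a level $k\geq m$ and an integer $n$,
\begin{equation}
\bar n:=\lfloor c_1n/d_k\rfloor\quad\text{satisfies}\quad\bar n\leq n/4\quad\text{and}\quad(\Lambda/a_k)^{\bar n}\leq\Lambda^{n/4}. \label{nbar}
\end{equation}

\subsection{Comparison with the reference noise}\label{sect:past}

We first show that a small change in one kick can be absorbed by a change of the initial point.

\begin{lemma}\label{exchange}
Let $l\geq m$ and let $\theta$ be small, depending on $l$. Let $\eta,\eta'\in\K'$ with $|\eta-\eta'|\leq\theta$, and let $\omega$ be a word of length $N$. Let $U\subset\B_{1/2}$ be a Borel subset of a slice of level $l$, and let $U^+\subset\B$ be its $C_l\theta$-neighbourhood in that slice. Then for every Borel set $B$,
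\[
\Leb\{u\in U:S_\omega(S(u)+\eta)\in B\}\leq2\Leb\{u\in U^+:S_\omega(S(u)+\eta')\in B^{[b_l^N]}\}.
\]
\end{lemma}

\textbf{Proof.} Put $\eta(t)=\eta+t(\eta'-\eta)$ for $t\in[0,1]$, and $n=N+1$. For $u\in\B$ consider the trajectory $u_0=u$, $u_1=S(u)+\eta(t)$, continued with the kicks $\omega$ up to time $n$. Define
\[
V(t,u)=-(\Pi_lJ_{0,n}|_{H_l})^{-1}\Pi_lJ_{1,n}(\eta'-\eta)\in H_l.
\]
This is a $C^1$ vector field, and $DS(u)V=-\Gamma_1(\eta'-\eta)$. Put $v_0=V$, $v_1=DS(u)V+\eta'-\eta\in F_1$ and $v_j=J_{1,j}v_1$ for $j\geq1$. Then $|v_j|\leq C_l\theta b_l^j$ for $0\leq j\leq n$, and $\Pi_lv_n=0$.

Let a dot denote the derivative in $u$ along a unit vector of $H_l$. For $0\leq j<n$,
\[
\dot v_{j+1}=DS(u_j)\dot v_j+D^2S(u_j)(\dot u_j,v_j),\qquad|\dot u_j|\leq\Lambda^j.
\]
Applying $\Gamma_{j+1}$ gives
\[
a_l|\Gamma_j\dot v_j|\leq|\Gamma_{j+1}\dot v_{j+1}|+C_l\theta(\Lambda b_l)^j.
\]
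We have $\Gamma_0\dot v_0=\dot v_0$ and $\Gamma_n\dot v_n=0$. Therefore, by (\ref{m}),
\[
|\dot v_0|\leq C_l\theta\sum_{j\geq0}(\Lambda b_l/a_l)^j\leq C_l\theta,
\]
uniformly in $\omega$ and $N$.

For small $\theta$, the flow $du/dt=V(t,u)$ started in $U$ exists up to time $1$ and stays in $U^+\subset\B_{1/4}$. Its time one map is injective, with Jacobian at least $1/2$. Along the flow, the derivative of $S_\omega(S(u(t))+\eta(t))$ is $v_n$, and $|v_n|\leq b_l^N$. A change of variables gives the result. $\square$

\medskip

Iterating, we compare an admissible chain with $\gamma$. What matters below is that the loss involves $d_m$ and $C_*$, but not the high level $L$.

\begin{lemma}\label{past}
Let $L\geq m$ and let $\theta$ be small, depending on $L$. Consider a $\theta$-chain with $u_0\in\B_1$, a word $\omega^0$ of length $n_0\geq1$, an integer $N\geq1$ and $0<\delta\leq d_m^{-s/2}/2$. For every Borel set $B$,
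\[
\P(S_{\omega^0}(u_N)\in B)\leq\delta^{-d_m}(4C_*)^N\,\gamma\big(S_{\omega^0}^{-1}B^{[\delta']}\big),\qquad\delta'=\delta\Lambda^{N+n_0}+b_m^N+2b_L^{n_0}.
\]
\end{lemma}

\textbf{Proof.} Let $\eta$ have an admissible law, and couple it with $\eta'\sim\ell$ so that $|\eta-\eta'|\leq\theta$. We apply Lemma \ref{exchange} for fixed $(\eta,\eta')$, take expectations and use (\ref{dom}). For a word $\omega$ of length $j$ this gives
\begin{equation}
\int_U\P\big(S_\omega(S(u)+\eta)\in B\big)\,du\leq2C_*\Leb(U^+)\,\gamma\big(S_\omega^{-1}B^{[b_l^j]}\big). \label{one}
\end{equation}
On slices of level $L$, the conditional law of $\gamma_0$ is uniform on a fixed box. For small $\theta$, the $C_L\theta$-neighbourhood of this box has at most twice its volume. Integrating (\ref{one}) over these slices, we obtain
\begin{equation}
\int\P\big(S_\omega(S(u)+\eta)\in B\big)\,\gamma(du)\leq4C_*\,\gamma\big(S_\omega^{-1}B^{[b_L^j]}\big). \label{two}
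\end{equation}

Now let $U\subset\B_{1/2}$ be the ball of radius $\delta$ around $u_0$ in $u_0+H_m$. Replacing $u_0$ by a uniform point of $U$ moves $S_{\omega^0}(u_N)$ by at most $\delta\Lambda^{N+n_0}$. Moreover $\Leb(U^+)\leq\delta^{-d_m}\Leb(U)$. We remove the kick $\eta_1$ by (\ref{one}) with $l=m$, conditionally on the later kicks. We then remove $\eta_2,\dots,\eta_N$, in this order, by (\ref{two}). The successive enlargements of $B$ add up to at most $\delta\Lambda^{N+n_0}+b_m^N+\sum_{j\geq n_0}b_L^j\leq\delta'$. $\square$

\subsection{Non-concentration of the slow covectors}\label{sect:cov}

The space $J_{0,n}^*H_m$ has dimension $d_m$. The next lemma shows that it rarely contains a vector which is almost orthogonal to a given space of much larger dimension. This is the only place where Assumption \ref{A3} is used.

\begin{lemma}\label{cov}
There is $c_2>0$ such that the following holds for every large level $k$, provided $\theta$ is small and $n$ is large, both depending on $k$. Let $W$ be a subspace of codimension at most one in a horizontal space of level $k$. For every $\theta$-chain,
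\[
\P\big(\exists\,\zeta\in J_{0,n}^*H_m:\ |\zeta|=1,\ |\Pi_W\zeta|\leq\Lambda^{-n/2}\big)\leq e^{-c_2d_kn}.
\]
\end{lemma}

\textbf{Proof. Step 1: a small ball estimate.} We prove that there is $c>0$ such that, with $r=\lfloor cd_k\rfloor$, for all $W$ as in the statement, all $|\zeta|\leq2$ and all $\tau>0$,
\begin{equation}
\gamma\{u:|DS(u)^*\zeta|\geq c_0/3,\ |\Pi_WDS(u)^*\zeta|\leq\tau\}\leq C_k\tau^r. \label{ball}
\end{equation}
Let $u\in\B_1$ belong to this set and put $\HH=\HH_{u,\zeta}$. The horizontal space $E\supset W$ is the range of an operator $\iota=\Pi_k+Q_kU\Pi_k$ with $\|U\|\leq C_0$. By Assumption \ref{A3},
\[
\|\Pi_k\HH\iota-\HH\|\leq\|Q_k\HH\|\,\|\iota\|+\|\HH Q_k\|(1+C_0)\leq Cd_k^{-a}.
\]
Thus, if $c$ is small and $k$ is large,
\[
\sigma_{r+1}(\Pi_k\HH\iota)\geq C^{-1}(r+1)^{-a}-Cd_k^{-a}\geq d_k^{-a}.
\]
Since $\iota=\Pi_E\iota$ and $W$ has codimension at most one in $E$, it follows that $\sigma_r(\Pi_k\HH\Pi_W)\geq1/C_k$.

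The adjoint $\Pi_W\HH\Pi_k$ is the derivative along $H_k$ of the map $u\mapsto\Pi_WDS(u)^*\zeta$, whose second derivative is bounded. So there are an $r$-dimensional space $Z\subset H_k$ and a ball of radius $1/C_k$ around $u$, in its slice, with the following property. Within the ball, on every translate of $Z$, the map multiplies distances by at least $1/C_k$. The part of the set (\ref{ball}) which lies in the ball and in such a translate has diameter at most $C_k\tau$. In each slice, $C_k$ of these balls cover the set. Since $\gamma_0$ has conditional density at most $C_k$ on the slices, Fubini's theorem gives (\ref{ball}).

\smallskip
\textbf{Step 2: one block.} Choose a level $l$ with $r/4\leq d_l\leq r/2$. Let $p$ be an integer and $\tau=(b_l/c_0)^p$. For $i=1,2$, let $A_i(W)$ be the set of $(v_0,\dots,v_p)\in\B^{p+1}$ for which there is $\zeta'$ with $|\zeta'|\leq c_0^{-p}$ such that $\zeta=DS(v_1)^*\cdots DS(v_p)^*\zeta'$ satisfies
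\[
|\zeta|\leq i,\qquad|DS(v_0)^*\zeta|\geq c_0/i,\qquad|\Pi_WDS(v_0)^*\zeta|\leq i\tau.
\]
Fix $v_1,\dots,v_p$. By (\ref{rank}) at level $l$, the possible vectors $\zeta$ lie within $C_k\tau$ of a space of dimension $d_l$. Those of norm at most $2$ have a $C_k\tau$-net with at most $C_k\tau^{-d_l}$ points. For $k$ and then $p$ large, we apply (\ref{ball}) to each point of the net and get
\[
\gamma^{\otimes(p+1)}(A_2(W))\leq C_k\tau^{r-d_l}\leq C_k\tau^{r/2}\leq C_k\exp\Big(-\frac{r^2p}{16C_0}\Big).
\]
By (\ref{dom}), for the chain with kicks of law $\ell$ started anywhere in $\B$, the law of the next $p+1$ states is at most $C_*^{p+1}\gamma^{\otimes(p+1)}$. So, for $k$ large, we can fix $p=p(k)$ such that these states belong to $A_2(W)$ with probability at most
\begin{equation}
e^{-c_3d_k^2(p+1)}, \label{block}
\end{equation}
where $c_3>0$ does not depend on $k$.

A $\theta$-chain with the same initial point can be coupled with this chain so that these $p+1$ states differ by at most $\theta\Lambda^{p+1}$. Let $\theta$ be small, depending on $k$ and $p$. If the states of the $\theta$-chain belong to $A_1(W)$, then those of the other chain belong to $A_2(W)$, with the same $\zeta'$. So (\ref{block}) also bounds the probability of $A_1(W)$ for a $\theta$-chain, uniformly in $W$ and in the initial point.

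\smallskip
\textbf{Step 3: iteration.} Suppose that the event in the statement occurs. Write $\zeta_j=J_{j,n}^*\zeta_n$ with $\zeta_n\in H_m$ and $\zeta_0=\zeta$. Put $W_j=J_{0,j}W$. This space has codimension at most one in a horizontal space of level $k$, and it is determined by $u_0,\dots,u_{j-1}$. We have $|\Pi_{W_j}\zeta_j|\leq a_k^{-j}\Lambda^{-n/2}$ and $|\zeta_{j+1}|\geq\Lambda^{-j-1}$. If $j+p+1\leq\bar n$ and $n$ is large, (\ref{nbar}) gives
\[
|\Pi_{W_j}\zeta_j|\leq\Lambda^{-n/4}|\zeta_{j+1}|\leq\tau|\zeta_{j+1}|.
\]
Taking $\zeta'=\zeta_{j+p+1}/|\zeta_{j+1}|$ and using (\ref{dual}), we see that $(u_j,\dots,u_{j+p})\in A_1(W_j)$.

We use this for $j=1,\ 1+(p+1),\ 1+2(p+1),\dots$. For large $n$ there are at least $c_1n/(2d_k(p+1))$ such blocks. Given $u_0,\dots,u_{j-1}$, each of these events has probability at most (\ref{block}). The lemma follows with $c_2=c_1c_3/2$. $\square$

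\subsection{A regularity lemma}\label{sect:lemma}

For an integer $n$ we consider functions
\begin{equation}
G=P_{\mu_1}\cdots P_{\mu_n}g,\qquad g:\B\to[-1,1],\qquad\Lip(g)\leq\Lambda^{20n}, \label{G}
\end{equation}
where the laws $\mu_i$ are $\theta$-admissible. Thus $\Lip(G)\leq\Lambda^{21n}$. We also put
\[
\rho=\Lambda^{-17n},\qquad\varepsilon=\Lambda^{-n/2}.
\]
Outside a very small set, $G$ is almost invariant under a shift of size $\rho$, which is much larger than the scale $\Lambda^{-20n}$ of $g$.

\begin{lemma}\label{flat}
Let $k$ and $\theta$ be as in Lemma \ref{cov} and let $n$ be large, depending on $k$. For $G$ as in (\ref{G}) and $h\in H_m$ with $|h|\leq\rho$, put
\[
B(\varepsilon)=\{u\in\B_1:|G(u+h)-G(u)|>\varepsilon\}.
\]
Then for every word $\omega^0$ of length $\bar n$,
\[
\gamma\big(S_{\omega^0}^{-1}B(\varepsilon)\big)\leq\Lambda^{9n}e^{-c_2d_kn}.
\]
\end{lemma}

\textbf{Proof.} We may assume $h\neq0$. Put $r=\Lambda^{-15n}$ and $\varpi=e^{-c_2d_kn}$, and fix $u\in\B_1$.

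\smallskip
\textbf{Step 1: linearization.} For $y=(x,t)$ in the Euclidean space $V=H_k\times\R$, put
\[
\Theta(y)=S_{\omega^0}(u+x)+t\,h/|h|,\qquad T=D\Theta(0).
\]
Then $\|T\|\leq2\Lambda^{\bar n}$, and $\Theta(y)\in\B$ for $|y|\leq r$. Let $\omega$ be a random word with law $\mu_1\otimes\dots\otimes\mu_n$, and let $(u_j)$ be the corresponding chain started at $\Theta(0)$. With $\Gamma_0$ taken at level $m$, define on all of $V$
\[
\varphi_\omega(y)=g(u_n+J_{0,n}\Gamma_0Ty),\qquad\Phi(y)=\E\varphi_\omega(y).
\]
For $|y|\leq r$ the second derivative of $S_\omega\circ\Theta$ is at most $\Lambda^{3n}$. So, by (\ref{m}) and (\ref{rank}),
\begin{equation}
|G(\Theta(y))-\Phi(y)|\leq\Lambda^{20n}\big(\Lambda^{3n}r^2+C\Lambda^{-10n}\Lambda^{\bar n}r\big)\leq\Lambda^{-n},\qquad|y|\leq r. \label{lin}
\end{equation}
The bounded function $\varphi_\omega$ depends on $y$ only through $\Pi_mJ_{0,n}Ty$. Hence its Fourier transform is supported in the subspace $N_\omega=T^*J_{0,n}^*H_m$ of $V$.

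\smallskip
\textbf{Step 2: a given high frequency is rarely present.} Let $\xi\in V$ with $|\xi|\geq\Lambda^n/r$. We claim that
\begin{equation}
\P(\operatorname{dist}(\xi,N_\omega)\leq1/r)\leq\varpi. \label{rare}
\end{equation}
On this event there is $\zeta\in J_{0,n}^*H_m$ with $|T^*\zeta-\xi/|\xi||\leq\Lambda^{-n}$. In particular $|\zeta|\geq\Lambda^{-\bar n}/4$. The space
\[
W=\{T(x,0):x\in H_k,\ (x,0)\perp\xi\}
\]
is deterministic, and it has codimension at most one in a horizontal space of level $k$. Since $|T(x,0)|\geq a_k^{\bar n}|x|$, we have $|\Pi_W\zeta|\leq a_k^{-\bar n}\Lambda^{-n}$. By (\ref{nbar}), $|\Pi_W\zeta|\leq\Lambda^{-n/2}|\zeta|$. So (\ref{rare}) follows from Lemma \ref{cov}.

\smallskip
\textbf{Step 3: orthogonality.} Fix a real Schwartz function $\chi$ on $V$ such that $\chi\geq1$ on the unit ball and $\widehat\chi$ is supported in the unit ball. Put $\chi_r=\chi(\cdot/r)$. The Fourier transform of $\chi_r\varphi_\omega$ vanishes outside $N_\omega^{[1/r]}$. By (\ref{rare}) and the Cauchy--Schwarz inequality,
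\[
|\widehat{\chi_r\Phi}(\xi)|^2\leq\varpi\,\E|\widehat{\chi_r\varphi_\omega}(\xi)|^2\qquad\text{for }|\xi|\geq\Lambda^n/r.
\]
Write $\chi_r\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ is obtained by a smooth frequency cutoff at scale $\Lambda^n/r$, equal to one on $\{|\xi|\leq\Lambda^n/r\}$. Since $|\varphi_\omega|\leq1$, Bernstein's inequality and Plancherel's theorem give
\begin{equation}
\Lip(\Phi_1)\leq C_k\Lambda^n/r,\qquad\|\Phi_2\|_{L^2(V)}^2\leq C_k\varpi\,r^{d_k+1}. \label{split}
\end{equation}

\smallskip
\textbf{Step 4: conclusion.} Let $U$ be the set of $x\in H_k$ with $|x|\leq r/2$ and $S_{\omega^0}(u+x)\in B(\varepsilon)$. Take $x\in U$ and $0\leq t\leq\Lambda^{-22n}$, and put $y=(x,t)$, $y'=(x,t+|h|)$. By (\ref{lin}) and the bound on $\Lip(G)$,
\[
|\Phi(y')-\Phi(y)|\geq\varepsilon-4\Lambda^{-n}.
\]
We have $\chi_r\geq1$ at $y$ and $y'$. Both $\chi_r$ and $\Phi_1$ vary by at most $C_k\Lambda^n\rho/r=C_k\Lambda^{-n}$ between these points. Therefore $|\Phi_2(y')-\Phi_2(y)|\geq\varepsilon/2$. Chebyshev's inequality and (\ref{split}) give
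\[
\Leb(U)\leq C_k\Lambda^{22n}\varepsilon^{-2}\varpi\,r^{d_k+1}=C_k\Lambda^{8n}\varpi\,r^{d_k}.
\]
The intersection of $\B_1$ with a slice of level $k$ is covered by $C_kr^{-d_k}$ balls of radius $r/2$ centred in that intersection. We sum over these balls and integrate over the slices. $\square$

\section{Proofs of the main results}\label{sect:proofs}

Theorem \ref{Main} will be deduced from an intermediate statement, in which the past and the future are put together. For $x\geq0$, let $\F(x)$ be the set of functions $f:\B\to[-1,1]$ with $\Lip(f)\leq\Lambda^x$.

\begin{proposition}\label{key}
There are $\theta_1>0$ and $n_1$ such that the following holds for $n\geq n_1$.

\smallskip
\textbf{A.} Let $G$ be as in (\ref{G}), with $\theta=\theta_1$, and let $h\in H_m$ with $|h|\leq\rho$. For every $\theta_1$-chain and every $t\geq4n$,
\[
\E|G(u_t+h)-G(u_t)|\leq3\Lambda^{-n/2}.
\]

\textbf{B.} Let $\mu$ be a law on $\K$ with $W_\infty(\mu,\ell)\leq\theta_1/2$ and put $P=P_\mu$. Let $\widetilde P$ be the transition operator for the kick $\eta+h$, where $\eta\sim\mu$ and $h$ is independent and uniform on the ball of radius $\rho$ in $H_m$. For $f\in\F(19n)$, put $f_1=\widetilde P^nP^nf$. Then
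\begin{equation}
P^{6n}f=P^{4n}f_1+\Lambda^{-n/3}f_2\qquad\text{with}\quad f_1\in\F(18n),\quad f_2\in\F(26n). \label{dec}
\end{equation}
\end{proposition}

\textbf{Proof. A.} Since $c_2$ does not depend on $k$, we can fix a large level $k$ with
\[
e^{c_2d_k}\geq(4C_*)^3\Lambda^{27d_m+10}.
\]
We then fix $L\geq m$ such that $b_L^{\bar n}\leq\Lambda^{-23n}$ for all large $n$. Finally we choose $\theta_1$ so small that Lemma \ref{past} holds for this $L$ and Lemma \ref{flat} for this $k$.

We apply Lemma \ref{past} with $N=3n$, $n_0=\bar n$ and $\delta=\Lambda^{-27n}$. For large $n$ we have $\delta'\leq\Lambda^{-22n}$, and so $\B_1\cap B(2\varepsilon)^{[\delta']}\subset B(\varepsilon)$. We condition on the state at time $t-3n-\bar n\geq1$, which lies in $\B_1$, and on the word $\omega^0$ formed by the last $\bar n$ kicks. Lemmas \ref{past} and \ref{flat} give
\[
\P(u_t\in B(2\varepsilon))\leq\Lambda^{27d_mn}(4C_*)^{3n}\Lambda^{9n}e^{-c_2d_kn}\leq\Lambda^{-n}.
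\]
The expectation is thus at most $2\varepsilon+2\Lambda^{-n}\leq3\Lambda^{-n/2}$.

\smallskip
\textbf{B.} For large $n$ the law of $\eta+h$ is $\theta_1$-admissible. We insert the perturbations $h$ one at a time:
\[
P^{6n}f-P^{4n}f_1=\sum_{i=0}^{n-1}P^{5n-1-i}(P-\widetilde P)G_i,\qquad G_i=\widetilde P^iP^{n-i}(P^if).
\]
Since $P^if\in\F(20n)$, each $G_i$ has the form (\ref{G}). The $i$th term equals $\E[G_i(u_t)-G_i(u_t+h)]$ with $t=5n-i$, for the chain with kick law $\mu$. By \textbf{A}, the sum is bounded by $3n\Lambda^{-n/2}\leq\Lambda^{-n/3}$.

Let now $|g|\leq1$ and $u,v\in\B$. To estimate $\widetilde Pg(u)-\widetilde Pg(v)$ we split $S(u)-S(v)$ into its components in $H_m$ and in $H_m^\perp$. The first is absorbed by a translation of $h$, whose cost in total variation is at most $C|u-v|/\rho$. The second has norm at most $\Lambda^{-3}|u-v|$, by (\ref{m}). Hence
\[
\Lip(\widetilde Pg)\leq C\rho^{-1}+\Lambda^{-3}\Lip(g).
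\]
Iterating this $n$ times from $P^nf\in\F(20n)$, we get $\Lip(f_1)\leq C\Lambda^{17n}\leq\Lambda^{18n}$. Finally $\Lip(f_2)\leq\Lambda^{n/3}(\Lambda^{25n}+\Lambda^{22n})\leq\Lambda^{26n}$. $\square$

\medskip

\textbf{Proof of Theorem \ref{Main}. Step 1: the reference chain.} Choose $\delta\in(0,1)$ so that $\min(\delta,\beta'_j)\leq\beta_j/2$ for all $j$. The box with half sides $\beta_j-\min(\delta,\beta'_j)$ has positive $\ell_0$-measure. If $|u|\leq\delta$ and $\eta\sim\ell$, the law of $S(u)+\eta$ dominates a fixed multiple of $\ell_0$ on this box. Moreover $|S(u)|\leq q|u|$ and $0$ is in the support of $\ell$. So the chain goes from $\B$ to $\{|u|\leq\delta\}$ in a fixed time, with probability bounded below. This is Doeblin's condition. Hence there is $\varepsilon_0\in(0,1]$ such that
\begin{equation}
\osc_\B P_\ell^jf\leq C\Lambda^{-2\varepsilon_0j}\qquad\text{for }|f|\leq1,\ j\geq0. \label{doeblin}
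\end{equation}

\smallskip
\textbf{Step 2: two recursive inequalities.} Put $\alpha=\varepsilon_0/100$. Fix $n_*\geq\max(n_1,2)$ such that
\begin{equation}
\Lambda^{\alpha(19-n/2)}+\Lambda^{-n/3+\alpha(19+9n)}\leq1\qquad\text{for all }n\geq n_*, \label{nstar}
\end{equation}
and put $x_*=19n_*$. Fix $j\geq x_*$ such that the right hand side of (\ref{doeblin}) is at most $\Lambda^{-\varepsilon_0j}/2$. Finally choose $\theta\leq\theta_1/2$ with $4\theta\Lambda^{j+x_*}\leq\Lambda^{-\varepsilon_0j}$.

Let $W_\infty(\mu,\ell)\leq\theta$ and $P=P_\mu$, and define
\[
\Omega_t(x)=\sup_{f\in\F(x)}\osc_\B P^tf\leq2.
\]
For $f\in\F(x_*)$, coupling the kicks gives $|P^jf-P_\ell^jf|\leq\theta\Lambda^{j+x_*}$. So $\osc_\B P^jf\leq\Lambda^{-\varepsilon_0j}$, and up to an additive constant $P^jf$ belongs to $\Lambda^{-\varepsilon_0j}\F(x_*+2j)$. From this and from (\ref{dec}) we obtain
\begin{align}
\Omega_t(x_*)&\leq\Lambda^{-\varepsilon_0j}\,\Omega_{t-j}(x_*+2j),&&t\geq j, \label{rec1}\\
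\Omega_t(19n)&\leq\Omega_{t-2n}(18n)+\Lambda^{-n/3}\,\Omega_{t-6n}(26n),&&n\geq n_*,\ t\geq6n. \label{rec2}
\end{align}

\smallskip
\textbf{Step 3: proof of A.} Put $C_1=2\Lambda^{\alpha j}$. We show by induction on $t$ that
\begin{equation}
\Omega_t(x)\leq C_1\Lambda^{\alpha(x-t/4)}\qquad\text{for all }x\geq0. \label{ind}
\end{equation}
Suppose first that $x\leq x_*$. If $t<j$, the right hand side is at least $2$. If $t\geq j$, then (\ref{rec1}) and the induction hypothesis give
\[
\Omega_t(x)\leq C_1\Lambda^{-\varepsilon_0j+4\alpha j}\Lambda^{-\alpha t/4}\leq C_1\Lambda^{-\alpha t/4}.
\]
Suppose now that $x>x_*$ and put $n=\lceil x/19\rceil$, so that $19n-19\leq x\leq19n$. If $t<6n$, the right hand side of (\ref{ind}) is again at least $2$. If $t\geq6n$, then (\ref{rec2}) and the induction hypothesis bound $\Omega_t(x)$ by $C_1\Lambda^{\alpha(x-t/4)}$ times the left hand side of (\ref{nstar}). This proves (\ref{ind}).

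The chain is Feller on the compact set $\B$, so it has a stationary measure $\pi_\mu$ there. Then (\ref{ind}) gives (\ref{mix}) for $u\in\B$. From an arbitrary point $u$ we have $|u_n|\leq q^n|u|+r_1-1$. So the chain is in $\B$ after a deterministic time $n_u\leq C\log(2+|u|)$. We decrease $\kappa$ so that $e^{-\kappa}\geq q$ and $e^{\kappa n_u}\leq2+|u|$. For $n\geq n_u$, (\ref{mix}) follows from the Markov property, and for $n<n_u$ from the bound on $|u_n|$. Uniqueness follows by integrating (\ref{mix}), for bounded Lipschitz $f$, against any stationary measure and using dominated convergence.

\smallskip
\textbf{Step 4: proof of B.} Write $l=l_0$ and let $\bar\pi$ be the image of $\pi_\mu$ under $\Pi_l$. Let $\psi$ be a smooth even probability density supported in the unit ball of $H_l$, and let $\psi_n$ be its rescaling to radius $\Lambda^{-19n}$. For a Borel function $\varphi:H_l\to[-1,1]$, put
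\[
F=\varphi*(\psi_n-\psi_{n+1}),\qquad f=F\circ\Pi_l.
\]
Then $f/C\in\F(19n)$. By (\ref{dec}) and stationarity,
\[
\Big|\int f\,d\pi_\mu\Big|\leq C\Lambda^{-n/3}+\sup_{u,\omega}|\E f(S_\omega(u+h))|.
\]
Here $u\in\B_1$, the word $\omega$ has length $n$, and $h$ is uniform on the ball of radius $\rho$ in $H_m$.

Put $Z=\Pi_l(S_\omega(u)+J_{0,n}h)$. Then
\[
|f(S_\omega(u+h))-F(Z)|\leq C\Lambda^{19n}\Lambda^{2n}\rho^2\leq C\Lambda^{-n}.
\]
By Assumption \ref{A2} and $a_l\geq1/\Lambda$, every $y\in H_l$ equals $\Pi_lJ_{0,n}h'$ for some $h'\in H_l\subset H_m$ with $|h'|\leq C_0\Lambda^n|y|$. So, for $|y|\leq\Lambda^{-19n}$, the laws of $Z$ and $Z+y$ are within $C\Lambda^{-18n}/\rho=C\Lambda^{-n}$ in total variation. This gives $|\E F(Z)|\leq C\Lambda^{-n}$. Taking the supremum over $\varphi$, we obtain
\[
\|\bar\pi*\psi_n-\bar\pi*\psi_{n+1}\|_{L^1}\leq C\Lambda^{-n/3}.
\]
Thus $\bar\pi*\psi_n$ converges in $L^1$, and $\bar\pi$ has a density. Since $d_l\geq d$, this proves \textbf{B}. $\square$

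\medskip

\textbf{Proof of Theorem \ref{ThNS}.} The three assumptions are verified in the appendices. Since $\ell_0$ has full support in $\K$, the reference laws are weakly dense. So it is enough to show that $\{\mu:W_\infty(\mu,\ell)\leq\theta\}$ is a weak neighbourhood of each reference law $\ell$.

By Strassen's theorem \cite{St}, $W_\infty(\mu,\ell)\leq\theta$ as soon as $\mu(B)\leq\ell(B^{[\theta]})$ for all nonempty closed $B\subset\K$. Let $0<\delta<\theta/4$ be smaller than the $\ell$-measure of every ball of radius $\theta/4$ centred in $\K$. If the Prokhorov distance between $\mu$ and $\ell$ is less than $\delta$, then $\mu(B)\leq\ell(B^{[\delta]})+\delta$. If $\K\subset B^{[\theta]}$, there is nothing to prove. Otherwise the connected set $\K$ contains a point at distance exactly $\theta/2$ from $B$. The ball of radius $\theta/4$ around this point lies in $B^{[\theta]}\setminus B^{[\delta]}$, so $\ell(B^{[\delta]})+\delta\leq\ell(B^{[\theta]})$.

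The last assertions hold because finitely supported laws are weakly dense, and the law of (\ref{dice}) converges weakly to $\ell_0$. $\square$

\appendix

\section{The dichotomy on the sphere}\label{app:A}

We use the classical Cauchy theory for the unforced equation (\ref{NS}); see \cite{Il} and \cite[Chapter 2]{KS}. The space $H$ is invariant, the equation is globally well posed in $H$, and $|w_t|\leq e^{-6\nu t}|w_0|$. The map $S:w_0\mapsto w_1$ is smooth from $H$ to every $H^r$, with derivatives bounded on bounded sets. This is Assumption \ref{A1}. Moreover, data in a bounded set $\B\subset H^s$, $s\geq2$, give solutions which are bounded in $C([0,1];H^s)\cap C^1([0,1];H^{s-2})$.

Put $A=-\Delta$ and let $\Pi$ be the orthogonal projection of $L^2(\mathbb S^2)$ on $H$. Then $DS(w_0)v_0=v_1$, where
\begin{equation}
\partial_tv+\nu Av+T_{w_t}v+R_{w_t}v=0,\qquad T_wv=\Pi\{\Delta^{-1}w,v\},\quad R_wv=\Pi\{\Delta^{-1}v,w\}. \label{linNS}
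\end{equation}
The operator $T_w$ is skew-symmetric of order one, and $R_w$ is bounded on $H$.

Let $\Psi^j$ denote the classical pseudodifferential operators of order $j$. We need the following facts from \cite{Ta}. Operators in $\Psi^j$ map $H^r$ to $H^{r-j}$, and $[\Psi^i,\Psi^j]\subset\Psi^{i+j-1}$. The operator $N=(A+1/4)^{1/2}-1/2$ equals $l$ on harmonics of degree $l$, and its real powers on $H$ are pseudodifferential. By Egorov's theorem, conjugation by $e^{i\sigma N}$ preserves $\Psi^j$ and depends smoothly on $\sigma$.

All these operations are continuous. So the finitely many operator norms used below are controlled by $\|w\|_{s_0}$ for some absolute integer $s_0$, and the identities extend by density from smooth $w$ to $w\in H^{s_0}$. We take $s=\max(s_0+2,20)$.

\begin{proposition}
The map $S$ satisfies Assumption \ref{A2}.
\end{proposition}

\textbf{Proof. Step 1: averaging.} The family $T(\sigma)=e^{i\sigma N}T_we^{-i\sigma N}$ is $2\pi$-periodic. Put
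\[
Y_w=\frac1{2\pi}\int_0^{2\pi}T(\sigma)\,d\sigma,\qquad Z_w=\frac i{2\pi}\int_0^{2\pi}(\sigma-\pi)T(\sigma)\,d\sigma,\qquad X_w=\frac1{2\nu}N^{-1/2}Z_wN^{-1/2}.
\]
The operator $Y_w\in\Psi^1$ is the block diagonal part of $T_w$. It is skew-symmetric and commutes with every $\Pi_l$. The block of $Z_w\in\Psi^1$ from degree $l$ to degree $k\neq l$ is that of $T_w$ divided by $k-l$, and its diagonal blocks vanish. So $Z_w$ is real and symmetric, and $[N,Z_w]=T_w-Y_w$. Thus $X_w\in\Psi^0$ is self-adjoint and linear in $w$. Since $A=N^2+N$,
\begin{equation}
\nu[A,X_w]-(T_w-Y_w)\in\Psi^0. \label{homol}
\end{equation}

We use the identity
\[
e^XBe^{-X}=B+\int_0^1e^{\tau X}[X,B]e^{-\tau X}\,d\tau.
\]
It shows that conjugation by $e^{\tau X_w}$ changes an operator of $\Psi^1$ by a bounded operator. Applying it to $B=\nu A$ and using (\ref{homol}), we find that
\[
e^{X_w}(\nu A+T_w)e^{-X_w}-(\nu A+Y_w)
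\]
is bounded on $H$. The time derivative of $X_{w_t}$ is $X_{\partial_tw_t}$, which is bounded too. So, if $v$ solves (\ref{linNS}), then $y_t=e^{X_{w_t}}v_t$ solves
\begin{equation}
\partial_ty+\nu Ay+Y_{w_t}y=B_ty,\qquad\|B_t\|\leq K, \label{conj}
\end{equation}
where $K$ depends only on $\nu$ and $\B$.

\smallskip
\textbf{Step 2: cones between two kicks.} Put $\mathcal C(z)=\{y:|Q_ly|\leq z|\Pi_ly|\}$, $p_1=|\Pi_ly_t|$ and $p_2=|Q_ly_t|$. The term $Y_{w_t}$ drops out of the energy identities for $\Pi_ly$ and $Q_ly$. Therefore
\[
p_1'\geq-\nu l(l+1)p_1-K(p_1+p_2),\qquad p_2'\leq-\nu(l+1)(l+2)p_2+K(p_1+p_2).
\]
The ratio $z=p_2/p_1$ satisfies $z'\leq-2\nu(l+1)z+K(1+z)^2$. Given $\varkappa\in(0,1)$, for large $l$ we get $z'\leq-\nu lz$ as long as $z\in[\varkappa,1/\varkappa]$. So $\mathcal C(\varkappa)$ and $\mathcal C(1/\varkappa)$ are forward invariant. With constants independent of $l$, we conclude:
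\begin{itemize}
\item[(i)] if $y_0\in\mathcal C(1/\varkappa)$, then $y_1\in\mathcal C(\varkappa)$ and $|y_1|\geq ce^{-\nu l(l+1)}|y_0|$;
\item[(ii)] if $y_1\notin\mathcal C(\varkappa)$, then $y_t\notin\mathcal C(\varkappa)$ for all $t$, and $|y_1|\leq Ce^{-\nu(l+1)(l+2)}|y_0|$.
\end{itemize}

\smallskip
\textbf{Step 3: cones across a kick.} Let $\B'$ be a closed centred ball of $H^s$ containing $\B\cup S(\B)$. It is compact in $H^{s_0}$. So the invertible operators $G=e^{X_w}e^{-X_{w'}}$, with $w,w'\in\B'$, form a norm compact family. The commutator $[X_w,X_{w'}]$ is compact. Hence $G$ is the sum of the positive definite operator $e^{X_w-X_{w'}}$ and of a compact operator.

We claim that $|\Pi_lGx|\geq c|x|$ for all $x\in H_l$, all such $G$ and all large $l$. If not, there are levels $l_i\to\infty$, operators $G_i\to G$ and unit vectors $x_i\in H_{l_i}$ with $\Pi_{l_i}G_ix_i\to0$. Every weak limit $x$ of the $x_i$ satisfies $Gx=0$, so $x_i\to0$ weakly. The decomposition of $G$ then gives $\liminf\<Gx_i,x_i\>>0$. But $\<Gx_i,x_i\>=\<\Pi_{l_i}Gx_i,x_i\>\to0$, a contradiction.

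For $y\in\mathcal C(\varkappa)$ we now have $|\Pi_lGy|\geq(c-C\varkappa)|\Pi_ly|$ and $|Q_lGy|\leq C|\Pi_ly|$. So we can fix $\varkappa$ such that, for all large $l$,
\begin{itemize}
\item[(iii)] $G\,\mathcal C(\varkappa)\subset\mathcal C(1/\varkappa)$ for every $G$ in the family.
\end{itemize}

\smallskip
\textbf{Step 4: conclusion.} Let $\mathcal D$ be the intersection of the cones $e^{-X_w}\mathcal C(1/\varkappa)$ over $w\in\B'$. Taking $w=0$, we see that $|v|\leq C_0|\Pi_lv|$ on $\mathcal D$. By (iii) with $w'=0$, we have $H_l\subset\mathcal D$. By (i) and (iii), for $u\in\B$ the operator $DS(u)$ maps $\mathcal D$ into itself, and on $\mathcal D$ it satisfies $|DS(u)v|\geq a_l|v|$ with $a_l=ce^{-\nu l(l+1)}$. This proves the two assertions on $E_j$.

Let $v\in F_j$ with $DS(u_j)v\neq0$, and put $y_1=e^{X_{S(u_j)}}DS(u_j)v$. If $y_1\in\mathcal C(\varkappa)$, then $DS(u_j)v\in\mathcal D$ by (iii). In that case $J_{j,n}v$ is a nonzero element of $\mathcal D$, which contradicts $\Pi_lJ_{j,n}v=0$. So (ii) applies, and $|DS(u_j)v|\leq b_l|v|$ with $b_l=Ce^{-\nu(l+1)(l+2)}$. Since $d_l\sim l^2$, the numbers $a_l,b_l$ have the required properties. $\square$

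\section{The Hessian on the sphere}\label{app:B}

We shall use Szeg\H o's limit theorem \cite{Gu} in the following form. If $B\in\Psi^0$ is self-adjoint, then $d_l^{-1}\|\Pi_lB\Pi_l\|_{HS}^2$ converges to the mean, over the unit cotangent bundle, of the square of the principal symbol of $B$. Here $\|\cdot\|_{HS}$ is the Hilbert--Schmidt norm.

\begin{proposition}
The map $S$ satisfies Assumption \ref{A3} with $a=2$.
\end{proposition}

\textbf{Proof.} Let $u\in\B$ and $|\zeta|\leq1$ with $|DS(u)^*\zeta|\geq c$, and put $\HH=\HH_{u,\zeta}$. All constants below are uniform in such $u$ and $\zeta$.

\smallskip
\textbf{Step 1: a formula for $\HH$.} Let $w_t$ be the solution with $w_0=u$. The operator $\mathcal L_t=T_{w_t}+R_{w_t}$ and its adjoint are bounded from $H^j$ to $H^{j-1}$ for $|j|\leq10$. So, for these $j$, a solution of (\ref{linNS}) with right hand side $F_t$ satisfies
\begin{equation}
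\sup_{t\leq1}\|v_t\|_j^2+\int_0^1\|v_t\|_{j+1}^2\,dt\leq C\Big(\|v_0\|_j^2+\int_0^1\|F_t\|_{j-1}^2\,dt\Big). \label{energy}
\end{equation}
The same holds for the adjoint equation, solved backwards in time. Let $\zeta_t$ be its solution with $\zeta_1=\zeta$, so that $\zeta_0=DS(u)^*\zeta$. Iterating (\ref{energy}) on subintervals, with $F=0$, gives
\begin{equation}
\|v_t\|_2\leq C\|v_0\|_{-4}\quad(t\geq\tfrac12),\qquad\|\zeta_t\|_{10}\leq C,\quad\|\zeta_t-\zeta_0\|_8\leq Ct\quad(t\leq\tfrac12). \label{smooth}
\end{equation}
In particular $\zeta_0$ lies in a fixed compact subset of $H^8\setminus\{0\}$.

Let $v_t,v'_t$ solve (\ref{linNS}) with initial values $v,v'$. Differentiating (\ref{NS}) twice, we obtain
\begin{equation}
\<\HH v,v'\>=-\int_0^1\<K_{\zeta_t}v_t,v'_t\>\,dt,\qquad\<K_fv,v'\>=\big\<f,\{\Delta^{-1}v,v'\}+\{\Delta^{-1}v',v\}\big\>. \label{Hess}
\end{equation}
Put $D_f=\{f,\cdot\}$. Integration by parts gives
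\[
K_f=\Pi(D_f\Delta^{-1}-\Delta^{-1}D_f)\Pi=A^{-1}\Pi[\Delta,D_f]\Pi A^{-1}.
\]
The differential operator $[\Delta,D_f]$ has order two, and its coefficients involve three derivatives of $f$. Hence $K_f$ maps $H^j$ to $H^{j+2}$, for $-3\leq j\leq0$, with norm at most $C\|f\|_8$.

\smallskip
\textbf{Step 2: the upper bound.} By (\ref{smooth}), the times $t\geq1/2$ contribute at most $C\|v\|_{-4}\|v'\|_{-4}$ to (\ref{Hess}). By (\ref{energy}), the remaining times contribute at most
\[
C\int_0^{1/2}\|v_t\|_{-3}\|v'_t\|_1\,dt\leq C\|v\|_{-4}|v'|.
\]
Therefore $\|\HH Q_l\|\leq Cl^{-4}\leq Cd_l^{-2}$.

\smallskip
\textbf{Step 3: the principal symbol.} Put $B_f=A^{1/2}K_fA^{1/2}\in\Psi^0$. At a unit covector $\xi$ its principal symbol is $-2\<\nabla_\xi\nabla^\perp f,\xi\>$. This vanishes identically only if $\nabla^\perp f$ is a Killing field, that is, if $f$ has degree at most one. For $f\in H$ this means $f=0$.

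The seminorms $f\mapsto d_l^{-1/2}\|\Pi_lB_f\Pi_l\|_{HS}$ are bounded by $C\|f\|_8$. So, by Szeg\H o's theorem, they converge uniformly on compact subsets of $H^8$ to a continuous norm. Thus $\|\Pi_lB_{\zeta_0}\Pi_l\|_{HS}\geq cl$ for large $l$. Put $\Pi'=\Pi_l-\Pi_{\lfloor\epsilon l\rfloor}$. Replacing $\Pi_l$ by $\Pi'$ changes this Hilbert--Schmidt norm by at most $C\epsilon l$. We fix $\epsilon>0$ so small that
\begin{equation}
\|\Pi'B_{\zeta_0}\Pi'\|_{HS}\geq cl\qquad\text{for all large }l. \label{HS}
\end{equation}

\smallskip
\textbf{Step 4: the lower bound.} On the range of $\Pi'$ we have $cl^2\leq A\leq Cl^2$. Define
\[
\HH_0=\int_0^\infty e^{-\nu tA}\,\Pi'K_{\zeta_0}\Pi'\,e^{-\nu tA}\,dt.
\]
Then $\nu(A\HH_0+\HH_0A)=\Pi'K_{\zeta_0}\Pi'$, so (\ref{HS}) gives $\|\HH_0\|_{HS}\geq cl^{-3}$.

Let $v,v'$ be unit vectors in the range of $\Pi'$. The difference $v_t-e^{-\nu tA}v$ solves (\ref{linNS}) with zero initial value and right hand side $-\mathcal L_te^{-\nu tA}v$. By (\ref{energy}) with $j=-2$,
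\[
\int_0^1\|v_t-e^{-\nu tA}v\|_{-1}^2\,dt\leq Cl^{-6},\qquad\text{while}\qquad\int_0^1\|e^{-\nu tA}v\|_{-1}^2\,dt\leq Cl^{-4}.
\]
For $t\leq1/2$ the operator $K_{\zeta_t}$ is bounded from $H^{-1}$ to $H^1$. So, on this interval, we may replace $v_t,v'_t$ in (\ref{Hess}) by $e^{-\nu tA}v,e^{-\nu tA}v'$ with an error $Cl^{-5}$. Replacing $\zeta_t$ by $\zeta_0$ then costs at most $C\int_0^\infty tl^{-2}e^{-cl^2t}\,dt\leq Cl^{-6}$. The times $t\geq1/2$ contribute at most $Cl^{-8}$, both to (\ref{Hess}) and to $\HH_0$. We conclude that
\[
\|\Pi'\HH\Pi'+\HH_0\|\leq Cl^{-5}.
\]

These operators have rank at most $Cl^2$, so $\|\Pi'\HH\Pi'\|_{HS}\geq cl^{-3}$ for large $l$. By Step 2, $\|\Pi'\HH\Pi'\|\leq Cl^{-4}$. Therefore at least $cl^2$ singular values of $\Pi'\HH\Pi'$, and hence of $\HH$, are larger than $cl^{-4}$. This holds for every large $l$, so $\sigma_i(\HH)\geq ci^{-2}$ for all $i$. $\square$

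\end{document}
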